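# Generating and counting transitive permutation groups: the sharp asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $S_n$ has at most $2^{(1/(8\pi)+o(1))n^2/\log n}$ transitive subgroups, and that each can be generated by $(1/\sqrt{2\pi}+o(1))\,n/\sqrt{\log n}$ elements. Both bounds are attained when $n$ is a power of $2$. The best previous upper bound for the number of transitive subgroups was $2^{O(n^2/\sqrt{\log n})}$. The bound on generators proves a conjecture of Tracey in its strongest form. We also find the sharp constants for normalizers and abelian quotients of transitive groups, and the asymptotics of all four quantities along the powers of any prime. The proofs do not use the classification of finite simple groups.

## 1. Introduction

Logarithms are to base $2$ unless indicated. We write $d(G)$ for the least number of generators of $G$ and $n_p$ for the $p$-part of $n$, and we put
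$$w=\frac{n}{\sqrt{\log n}}.$$
Let $t(n)$ be the number of transitive subgroups of $S_n$. Taking maxima over all transitive $G\le S_n$, define
$$d(n)=\max d(G),\qquad \nu(n)=\max|N_{S_n}(G):G|,\qquad a(n)=\max|G:G'|.$$

### Previous results

**Generators.** Following Kovács and Newman [KN] and Bryant, Kovács and Robinson [BKR], Lucchini, Menegazzo and Morigi [LMM] proved that $d(n)=O(w)$, using the classification of finite simple groups. The examples of [KN] show that this order of magnitude is attained. Tracey [T1, T2] proved that $d(n)\le(\sqrt3/2)w$ for all $n\ge2$, a constant forced by degree $8$. He conjectured [T1, §1] that the best asymptotic constant $\tilde c$ satisfies $1/\sqrt{2\pi}\le\tilde c<\sqrt{2/\pi}$.

**Enumeration.** The problem of estimating $t(n)$ goes back to Pyber [P]. The best known upper bound was $\log t(n)=O(n^2/\sqrt{\log n})$; see [L] for prime powers and [LMM] in general. The Kovács–Newman groups give a lower bound of order only $n^2/\log n$ along the powers of a fixed prime. By comparison, $S_n$ is known to have $2^{(1/16+o(1))n^2}$ subgroups [RT]. Along the powers of a fixed prime it has $2^{\Theta(n\log n)}$ minimally transitive subgroups [P, XZ].

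**Normalizers and abelian quotients.** Guralnick, Maróti and Pyber [GMP, Theorem 1.7] proved that $\log\nu(n)\le2w+(\log n)^2$. Lucchini, Sabatini and Spiga [LSS] proved that $\log a(n)\le2w$, answering a question of Kovács and Praeger.

### New results

**Theorem 1.1.** *As $n\to\infty$,*
$$\log t(n)\le\Big(\frac1{8\pi}+o(1)\Big)\frac{n^2}{\log n},$$
*and each of $d(n)$, $\log\nu(n)$ and $\log a(n)$ is at most*
$$\Big(\frac1{\sqrt{2\pi}}+o(1)\Big)\frac n{\sqrt{\log n}}.$$
*Equality holds in all four estimates as $n$ runs through the powers of $2$.*

Since $\log n!=o(w^2)$, the same holds if transitive groups are counted up to conjugacy.

We prove a more precise statement. For a prime $p$ put
$$\kappa_p=\frac1p\sqrt{\frac{6\log p}{\pi(p^2-1)}},$$
and let $p(n)$ be the prime $p$ for which $n_p$ is largest.

**Theorem 1.2.** *Let $p=p(n)$. As $n\to\infty$,*

1. $d(n)\le(\kappa_p+o(1))\,w$;
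2. $\log\nu(n)$ *and* $\log a(n)$ *are at most* $(\kappa_p\log p+o(1))\,w$;
3. $\log t(n)\le(\tfrac14\kappa_p^2\log p+o(1))\,w^2$.

*Equality holds throughout along the powers of any fixed prime. If instead $n_p\le n^{1-\varepsilon}$ for a fixed $\varepsilon>0$, then the upper bounds hold with $\kappa_p$ replaced by $0$.*

Theorem 1.1 follows, because $\kappa_p\le\kappa_p\log p\le\kappa_2=1/\sqrt{2\pi}$ for every prime $p$.

### Outline

Sections 3 and 4 give a sharp bound for $|G:N|$ when $G$ is transitive and $N$ is a normal subgroup with few orbits. The use of leading terms and antichains comes from [BKR]. The new point is that the different layers of a transitive $p$-group interact, so they cannot all contribute their maximum at once.

Section 5 shows that every transitive $G$ has such an $N$ inside a subgroup with $o(w)$ generators. This gives the bound on $d(G)$.

Sections 6 and 7 show that $N$ can be taken from a list of only $2^{o(w^2)}$ groups. It then remains to count the subgroups of $N_{S_n}(N)/N$.

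## 2. Preliminaries

Throughout, $n$ is sufficiently large, and error terms are uniform over the groups considered. We use the following standard facts.

**(F1)** A $p$-subgroup of $S_n$ has order at most $p^{n/(p-1)}$. If all orbits of a finite group have length $u$, then all orbits of a Sylow $q$-subgroup have length at least $u_q$.

**(F2)** Every integer $u>1$ has a prime divisor $q$ with $u_q\ge\frac12\log u$. This follows from Chebyshev's bound $\operatorname{lcm}(1,\dots,x)\le4^x$.

**(F3)** A transitive group of degree $m$ has a transitive subgroup generated by at most $\log m$ elements [NV, Lemma 3.1].

**(F4)** If $r$ is large and $R\le S_r$ is primitive and does not contain $A_r$, then $\log|R|\le r^{2/3}$. This is a weak form of Babai's classification-free bounds [B1, B2].

Write $[p]=\{0,\dots,p-1\}$ and order $[p]^l$ coordinatewise. The *rank* of a vector is the sum of its entries. Let $\mu_p(l)$ be the largest number of vectors of any one rank.

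**(F5)** The set $[p]^l$ can be partitioned into $\mu_p(l)$ chains [BTK]. For fixed $p$, the local limit theorem gives
$$\mu_p(l)\sim p^l\sqrt{\frac6{\pi(p^2-1)l}}.$$
In particular $\mu_p(k-1)\sim\kappa_pw$ when $n=p^k$. Also $\mu_p(l)=O(p^l/\sqrt{l+1})$ uniformly in $p$.

For the uniform bound, split $[p]$ into consecutive pairs and at most one singleton. This partitions $[p]^l$ into Boolean cubes. All but a proportion $O(1/l)$ of the points lie in cubes of dimension at least $l/2$, and Sperner's theorem applies to each cube.

### The lower bounds

We recall the Kovács–Newman groups. Let $n=p^k$, and let $G_j$ consist of the permutations
$$(x,y)\mapsto(x+c,\;y+f(x))$$
of $\mathbb F_p^{k-1}\times\mathbb F_p$. Here $c\in\mathbb F_p^{k-1}$, and $f$ has total degree at most $j$ and degree less than $p$ in each variable. Every $G_j$ with $j\ge0$ is transitive.

For $j\ge1$, taking the degree-$j$ part of $f$ is a homomorphism on $G_j$ with kernel $G_{j-1}$. So for a suitable $j$, the quotient $G_j/G_{j-1}$ is elementary abelian of rank $\mu=\mu_p(k-1)$. Every group between $G_{j-1}$ and $G_j$ is transitive. Hence
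$$d(n)\ge\mu,\qquad\nu(n)\ge p^\mu,\qquad a(n)\ge p^\mu,\qquad t(n)\ge p^{\lfloor\mu^2/4\rfloor}.$$
By (F5), these are the lower bounds in Theorem 1.2.

### Two lemmas

**Lemma 2.1.** *A transitive group $G\le S_n$ has a block system $\Sigma$, possibly consisting of singletons, with $m$ blocks of size $b\le(\log n)^{14}$ and the following property. The induced group $\bar G=G^\Sigma$ has a subgroup $M$, either trivial or minimal normal, such that*
$$d(M)+\log|\bar G:M|\le n/(\log n)^3.$$

*Proof.* Put $\ell=\log n$ and take a maximal chain of block systems. If one of them has block size in $[\ell^4,\ell^{14}]$, choose it and take $M=1$. Then $\log|\bar G|\le m\log m\le n/\ell^3$.

Otherwise let $\Sigma$ be the last system in the chain with block size below $\ell^4$. The next system gives an embedding $\bar G\le R\wr S_{m'}$. Here $R$ is the primitive group induced by a block stabilizer, its degree is $r>\ell^{10}$, and $m'\le n/r$. If $R\not\ge A_r$, then (F4) gives $\log|\bar G|\le m'(r^{2/3}+\ell)\le n/\ell^3$, and we again take $M=1$.

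If $R\ge A_r$, put $M=\bar G\cap A_r^{m'}$. Then $\log|\bar G:M|\le m'(1+\ell)$. The projections of $M$ are normal in $R$, so $M$ is trivial or subdirect in $A_r^{m'}$. In the second case $M$ is a direct product of diagonal copies of $A_r$ with disjoint supports. These are permuted transitively by $\bar G$. So $M$ is minimal normal and $d(M)\le2m'$. ∎

Let $K$ be the kernel of the action of $G$ on $\Sigma$. By Lemma 2.1 and (F3), there is a transitive subgroup $G_0\le G$ with
$$G=G_0K,\qquad d(G_0)\le2n/(\log n)^3.\tag{2.1}$$

The next lemma is essentially due to Borovik, Pyber and Shalev [BPS].

**Lemma 2.2.** *If $|X|=\prod_qq^{a_q}\le2^y$, then the logarithm of the number of subgroups of $X$ is at most $\frac14\sum_qa_q^2\log q+o(y^2)$ as $y\to\infty$.*

*Proof.* A group of order $q^a$ has no more subgroups than $\mathbb F_q^a$ has subspaces [LS, §1.6], hence at most $4(a+1)q^{a^2/4}$. So the number of $q$-subgroups of $X$ is at most $4|X|(a_q+1)q^{a_q^2/4}$. Every subgroup is generated by one Sylow subgroup for each prime, and $|X|$ has $o(y)$ distinct prime divisors. ∎

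## 3. Transitive $p$-groups

We use Kaloujnine's description [K] of permutation $p$-groups by polynomials. A permutation $g$ of $\mathbb F_p^k$ is *triangular* if
$$g(x)_j=x_j+g_j(x_1,\dots,x_{j-1})\qquad(1\le j\le k).$$
It then also acts on $\mathbb F_p^l$ for every $l\le k$.

**Lemma 3.1.** *Let $T\trianglelefteq E$ be transitive $p$-groups of degree $p^k$. The points can be labelled by $\mathbb F_p^k$ so that all elements of $E$ are triangular and, for each $i$, some $\tau\in T$ has $\tau_1=\dots=\tau_{i-1}=0$ and $\tau_i=1$.*

*Proof.* Use induction on $k$. Choose $z\in T\cap Z(E)$ of order $p$. It is semiregular. Label its orbits by induction, and choose the last coordinate on each orbit so that $z$ adds $1$ to it. Elements of $E$ commute with $z$, so they are triangular. ∎

Represent functions $\mathbb F_p^l\to\mathbb F_p$ by polynomials with exponent vectors in $[p]^l$. For distinct $\alpha,\beta\in\mathbb Z^l$, write $\alpha\prec\beta$ if $\alpha$ is smaller in the last coordinate where they differ. Shorter vectors are padded with zeros, and $\mathbf e_i$ denotes the $i$th unit vector.

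For $f\ne0$, let $\operatorname{lead}(f)$ be the $\prec$-largest exponent occurring in $f$. For a space $V$ of functions, let $\operatorname{lead}(V)$ be the set of leading exponents of its nonzero elements. Then $|\operatorname{lead}(V)|=\dim V$.

**Lemma 3.2.** *Let $g$ be triangular, with $g_1=\dots=g_{i-1}=0$, $g_i\ne0$ and $\operatorname{lead}(g_i)=\alpha$. Let $\operatorname{lead}(f)=\beta\in[p]^l$. If $\beta_i\ge1$ and $\alpha+\beta\in[p]^l$, then*
$$\operatorname{lead}(f\circ g-f)=\beta+\alpha-\mathbf e_i.$$

*Proof.* Expand $f\circ g-f$ in the polynomial ring. Each term arises from a term of $f$ by replacing one or more factors $x_j$, with $j\ge i$, by a term of $g_j$. A replacement by a term of exponent $\eta$ changes the exponent by $\eta-\mathbf e_j$. We have
$$\eta-\mathbf e_j\preceq\alpha-\mathbf e_i\prec0,$$
with equality on the left only if $j=i$ and $\eta=\alpha$.

So the largest exponent is $\beta+\alpha-\mathbf e_i$. Its coefficient is $\beta_i$ times the product of the two leading coefficients, which is nonzero. This exponent lies in $[p]^l$, and the reductions $x_j^p\to x_j$ only lower the other exponents. ∎

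Apply this to the elements $\tau$ of Lemma 3.1, for which $\alpha=0$. We obtain the following.

> **(3.1)** If $V$ is a $T$-invariant space of functions, then $\operatorname{lead}(V)$ is a down-set in $[p]^l$. Each of its non-maximal elements has the form $\operatorname{lead}(f\circ\tau-f)$ with $f\in V$ and $\tau\in T$.

**Proposition 3.3.** *Let $T\trianglelefteq E$ be transitive $p$-groups of degree $p^k$, and let $A\trianglelefteq E$. Write $|A:[A,T]|=p^e$. Then $e=O(p^{k-1}/\sqrt k)$ uniformly in $p$. For fixed $p$ and $k\to\infty$,*
$$e\le(1+o(1))\,\mu_p(k-1).$$

*Proof.* Use the labelling of Lemma 3.1. On the subgroup $\{g\in A:g_1=\dots=g_{j-1}=0\}$, the map $g\mapsto g_j$ is a homomorphism. Its image $A_j$ is a space of functions on $\mathbb F_p^{j-1}$, and $|A|=\prod_j|A_j|$. Define $B_j$ in the same way for $B=[A,T]$.

Conjugation acts on these spaces by substitution. Hence $A_j$ is $E$-invariant, and $f\circ\tau-f\in B_j$ for all $f\in A_j$ and $\tau\in T$. Let $D_j=\operatorname{lead}(A_j)$, and let $Y_j$ be the set of maximal elements of this down-set. By (3.1),
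$$e\le\sum_{j=1}^k|Y_j|.$$
Each $Y_j$ is an antichain, so $|Y_j|\le\mu_p(j-1)$. With (F5) this proves the uniform bound.

Now fix $p$. Let $i$ be the least index such that $i>k-\sqrt k$ and $|D_i|\ge p^{i-1}/k$. The indices below $i$, or all indices if there is no such $i$, contribute
$$O(p^k/k)=o(\mu_p(k-1)).$$
So assume that $i$ exists. Put $l=i-1$, so that $l\sim k$, and put $h=\lceil l^{2/3}\rceil$.

*Step 1: almost all small supports occur in $D_i$.* Let $\mathcal D$ be the family of sets $S\subseteq\{1,\dots,l\}$ such that $D_i$ contains every vector of $[p]^l$ supported in $S$. Let $\pi_j$ be the proportion of $j$-sets that lie in $\mathcal D$. The family is closed under taking subsets, so $\pi_j$ is non-increasing in $j$. We claim that $\pi_h=1-o(1)$.

Choose $\alpha\in[p]^l$ uniformly at random. The set $\{u:\alpha_u=p-1\}$ is a binomial random set of density $1/p$. It lies in $\mathcal D$ whenever $\alpha\in D_i$, hence with probability at least $1/k$. Its size is below $j_0=\lfloor l/(2p)\rfloor$ with exponentially small probability. Therefore $\pi_{j_0}\ge1/(2k)$.

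Following Bollobás and Thomason [BT], take $y=\lfloor j_0/h\rfloor$ independent random $h$-sets. Their union has size at most $j_0$ and is uniformly distributed given its size. If the union lies in $\mathcal D$, then so do all $y$ sets. Thus $\pi_h^y\ge1/(2k)$. Since $y$ has order $k^{1/3}$, the claim follows.

*Step 2: good chains.* Let $Z$ be the set of vectors in $[p]^l$ whose rank is within $h/3$ of $(p-1)l/2$. By Hoeffding's inequality, only $o(\mu_p(l))$ vectors lie outside $Z$. By (F5), we can partition $Z$ into at most $\mu_p(l)$ chains.

For each chain $C$, choose $\alpha_C\in[p]^l$ covering the top element of $C$. The vector $\alpha_C$ differs from the bottom element of $C$ in at most $h$ coordinates. Call $C$ *good* if this set of coordinates lies in $\mathcal D$. In that case $\alpha_C-\alpha\in D_i$ for every $\alpha\in C$.

Apply a random permutation of the coordinates to all the chains and all the $\alpha_C$. Each chain becomes good with probability at least $\pi_h$. We may therefore assume that only $o(\mu_p(l))$ chains are not good.

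*Step 3: each later layer loses a factor $p$.* Let $j>i$. Write the elements of $[p]^{j-1}$ as $(\alpha,c,\gamma)\in[p]^l\times[p]\times[p]^{j-1-i}$. We claim that, for a good chain $C$ and a fixed $\gamma$, the set $C\times[p]\times\{\gamma\}$ contains at most one element of $Y_j$.

Suppose that it contains two, say $(\alpha,c,\gamma)$ and $(\alpha',c',\gamma)$. They are incomparable, so $c\ne c'$, and we may assume $c>c'$. Since $\alpha_C-\alpha\in D_i$, there is $g\in A$ with $g_1=\dots=g_{i-1}=0$ and $\operatorname{lead}(g_i)=\alpha_C-\alpha$. Lemma 3.2 then gives $(\alpha_C,c-1,\gamma)\in D_j$. This vector is strictly larger than $(\alpha',c',\gamma)$, a contradiction.

For any other chain, the corresponding set contains at most $p$ elements of $Y_j$. Taking account also of the vectors outside $Z$, we get
$$|Y_j|\le(1+o(1))\,p^{j-1-i}\mu_p(l),$$
uniformly for $j>i$. Finally, by (F5),
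$$\sum_{j\ge i}|Y_j|\le(1+o(1))\,\mu_p(l)\Big(1+\sum_{j=i+1}^kp^{j-1-i}\Big)\le(1+o(1))\,\mu_p(l)\,p^{k-i}\sim\mu_p(k-1).\qquad∎$$

## 4. Normal subgroups with few orbits

**Theorem 4.1.** *Fix $0<\delta\le1/4$. Let $G\le S_n$ be transitive, and let $N\trianglelefteq G$ have at most $2n^\delta$ orbits. Put $p=p(n)$ and write $|G:N|=p^ev$ with $p\nmid v$. Then*
$$\log v=o(w),\qquad e\log p\le\Big(\frac{\kappa_p\log p}{\sqrt{1-\delta}}+o(1)\Big)w.$$
*If $n_p\le n^{1-2\delta}$, then $e\log p=o(w)$.*

*Proof.* Take $\Sigma,m,b,\bar G,M$ as in Lemma 2.1. Let $K$ be the kernel on $\Sigma$ and let $\bar N=N^\Sigma$. Then
$$|G:N|=|\bar G:\bar N|\,|K:K\cap N|.$$

*The action on blocks.* If $M\le\bar N$, then $|\bar G:\bar N|\le|\bar G:M|$. Otherwise $M$ centralizes $\bar N$. An element of $M$ is then determined by the image of one block from each $\bar N$-orbit, so $\log|M|\le2n^\delta\log n$. In both cases $\log|\bar G:\bar N|=o(w)$.

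The $N$-orbits on $\Sigma$ have a common length $u$, which divides $n$ and satisfies $u\ge n^{1-\delta-o(1)}$. Call a prime $q$ *dominant* if $\log(u/u_q)<(\log n)^{2/3}$. A dominant prime has $n_q\ge u_q\ge n^{1-\delta-o(1)}$. So only $p$ can be dominant, and it is not dominant if $n_p\le n^{1-2\delta}$.

*Primes that are not dominant.* Let $q$ be such a prime, and let $Q$ be a Sylow $q$-subgroup of $K$. By (F2) there is a prime $r\ne q$ with $u_r\ge\frac12(\log n)^{2/3}$.

Since $[K,N]\le K\cap N$, the group $N$ normalizes $(K\cap N)Q$. The Sylow $q$-subgroups of $(K\cap N)Q$ are conjugate under $K\cap N$, so the Frattini argument gives $N=(K\cap N)N_N(Q)$. Thus $N_N(Q)$ has the same orbits on $\Sigma$ as $N$. By (F1), a Sylow $r$-subgroup $D$ of $N_N(Q)$ has at most $m/u_r$ orbits on $\Sigma$.

We have $[Q,D]\le Q\cap N$, so coprime action gives $Q=(Q\cap N)C_Q(D)$. An element of $C_Q(D)$ is determined by its action on one block from each $D$-orbit. By (F1),
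$$\log|K:K\cap N|_q\le\log|C_Q(D)|\le\frac m{u_r}\cdot\frac{b\log q}{q-1}.$$
Only primes $q\le b$ divide $|K|$. So the sum over all non-dominant primes is
$$O\big(n(\log\log n)^2/(\log n)^{2/3}\big)=o(w).$$

*The dominant prime.* It remains to bound $e$ when $p$ is dominant. Let $P$ be a Sylow $p$-subgroup of $G$ and put $Q=P\cap N$. Then $|P:Q|=p^e$, and $Q$ is a Sylow subgroup of $N$. The $N$-orbits on points have length divisible by $u$, so the orbits $\Delta_1,\Delta_2,\dots$ of $Q$ have length at least $u_p\ge n^{1-\delta-o(1)}$. Let $A$ be the subgroup of $P$ that stabilizes every $\Delta_i$. Then $\log|P:A|\le n^{\delta+o(1)}$.

For $X\le A$, let $X_i$ be the group induced on $\Delta_i$ by the pointwise stabilizer in $X$ of $\Delta_1\cup\dots\cup\Delta_{i-1}$. Then
$$|A:Q|=\prod_i|A_i:Q_i|,\qquad A_i\trianglelefteq A^{\Delta_i},\qquad[A_i,Q^{\Delta_i}]\le Q_i.$$
Apply Proposition 3.3 with $E=A^{\Delta_i}$ and $T=Q^{\Delta_i}$, and sum over $i$. For fixed $p$ we obtain
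$$e\le(\kappa_p+o(1))\sum_i\frac{|\Delta_i|}{\sqrt{\log|\Delta_i|}}+o(w)\le\Big(\frac{\kappa_p}{\sqrt{1-\delta}}+o(1)\Big)w.$$
Uniformly in $p$ we obtain $e\log p=O(w(\log p)^{3/2}/p)+o(w)$. Since $(\log p)^{3/2}/p\to0$ as $p\to\infty$, the two estimates together give the stated bound uniformly in $p$. ∎

**Proof of the upper bounds in Theorem 1.2(2).** For $\nu(n)$, apply Theorem 4.1 to $G\trianglelefteq N_{S_n}(G)$.

For $a(n)$, use (F3) to choose a transitive $H\le G$ with $d(H)\le\log n$, and apply Theorem 4.1 to $N=G'H$. By Landau's bound, elements of $S_n$ have order $2^{O(\sqrt{n\log n})}$. So the abelian group $N/G'$ has order $2^{o(w)}$.

In both cases let $\delta\to0$. If $n_p\le n^{1-\varepsilon}$, use the last assertion of Theorem 4.1 with $\delta\le\varepsilon/2$. ∎

## 5. Almost normal subgroups with few generators

The second half of the next proof is a quantitative variant of a theorem of Schlichting [S] and of Bergman and Lenstra [BL].

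**Lemma 5.1.** *Let $H_0\le G$ be finite groups and let $c\ge2$. There are subgroups $N\le H\le G$ such that $N\trianglelefteq G$, $|H:N|\le2c$, and $H$ is generated by $H_0$ together with at most*
$$\frac{\log|G:H_0|}{\log c}+2c^2$$
*further elements.*

*Proof.* Starting from $H_0$, adjoin one element at a time for as long as some element multiplies the order by more than $c$. After at most $\log|G:H_0|/\log c$ steps we reach a subgroup $J$ with $|\langle J,g\rangle:J|\le c$ for all $g\in G$. Both $J$ and $J^g$ lie in $\langle J,g\rangle$, so
$$|J\cap J^g|\ge|J|/c\qquad\text{for all }g\in G.$$

Let $\rho(x)$ be the probability that $x\in J^g$, for a uniformly random $g\in G$. This is a class function on $G$, and
$$\sum_{x\in G}\rho(x)=|J|,\qquad\sum_{x\in J}\rho(x)\ge|J|/c.$$
So the normal subset $S=\{x:\rho(x)\ge1/(2c)\}$ satisfies $|S\cap J|\ge|J|/(2c)$. Put $N=\langle S\rangle$ and $H=JN$. Then $N\trianglelefteq G$ and $|H:N|=|J:J\cap N|\le2c$.

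If $x\in J^g$, then $|Jx\cap J^g|=|J\cap J^g|\ge|J|/c$. Hence for $x\in S$,
$$\sum_{y\in Jx}\rho(y)=\mathbb E_g|Jx\cap J^g|\ge\rho(x)\frac{|J|}c\ge\frac{|J|}{2c^2}.$$
So $S$ meets at most $2c^2$ cosets $Jx$. The group $H$ is generated by $J$ and one representative of each of them. ∎

**Proof of the upper bound in Theorem 1.2(1).** Fix $0<\delta\le1/4$ and take $G_0$ as in (2.1). Then
$$\log|G:G_0|\le\log|K|\le n\log b=O(n\log\log n).$$
Apply Lemma 5.1 with $H_0=G_0$ and $c=n^\delta$. The resulting group $H$ is transitive, and $d(H)=O(n\log\log n/\log n)=o(w)$. The group $N$ has at most $|H:N|\le2n^\delta$ orbits. Since $N\le H$, we have, in the notation of Theorem 4.1,
$$d(G)\le d(H)+d(G/N)\le o(w)+e+\log v.$$
Apply Theorem 4.1 and let $\delta\to0$. The case $n_p\le n^{1-\varepsilon}$ follows as before. ∎

## 6. Counting invariant $p$-groups with few generators

To count the groups $H$ of Lemma 5.1, we must specify on the order of $n/\log n$ generators. Writing them down directly would cost on the order of $w^2$ bits, which is too much for the sharp constant. This section reduces the cost to $o(w^2)$.

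Let $T$ be a finite group acting transitively on a set $\Sigma$ of size $m$. An *induced module* is a finite right $\mathbb F_pT$-module $W=\bigoplus_{\sigma\in\Sigma}W_\sigma$ with $W_\sigma t=W_{\sigma t}$ for all $t\in T$. A *section* is a quotient of a submodule. Ideals are two-sided unless stated otherwise.

Let $D$ be a Sylow $q$-subgroup of $T$, where $q\ne p$. By (F1), $D$ has at most $m/m_q$ orbits on $\Sigma$. So $W$ is generated as a $D$-module by at most $\dim W/m_q$ elements. Maschke's theorem now gives the following.

> **(6.1)** Every section of $W$ is generated as a $D$-module by at most $\dim W/m_q$ elements.

**Lemma 6.1.** *Fix a prime $p$ and a constant $\lambda\ge1$, and put $s=\lambda\log m$. There is a function $\phi=\phi(m)\to0$, depending only on $p$ and $\lambda$, with the following property. Suppose that $m_q\le s$ for every prime $q\ne p$. If a section $U$ of an induced module $W$ is annihilated by an ideal $L$ of $\mathbb F_pT$ of codimension at most $s$, then $\dim U\le\phi\dim W$.*

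*Proof. Case 1: $m_p\ge\sqrt m$.* Restrict to a Sylow $p$-subgroup $D$ of $T$. The stabilizer $D_\sigma$ has only trivial composition factors on $W_\sigma$. So $W$ has a series whose factors are permutation modules on $D$-orbits, each of dimension $p^k\ge\sqrt m$ for some $k$. This gives a series of $U$ whose factors are sections $A/B$ of these permutation modules. Since $L$ annihilates $U$, every cyclic submodule of $A/B$ has dimension at most $s$.

Label the orbit by Lemma 3.1, and regard $A$ and $B$ as spaces of functions on $\mathbb F_p^k$. Put $Y=\operatorname{lead}(A)\setminus\operatorname{lead}(B)$. Suppose that $\gamma\le\beta$ both lie in $Y$. Choose $f\in A$ with leading exponent $\beta$, and let $A'$ be the submodule generated by $B$ and $f$. By (3.1), the interval $[\gamma,\beta]$ lies in $\operatorname{lead}(A')\setminus\operatorname{lead}(B)$, so it has at most $s$ elements.

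Hence $\gamma$ and $\beta$ differ in at most $\log s$ coordinates, and every chain in $Y$ has at most $1+p\log s$ elements. By (F5),
$$\dim A/B=|Y|\le(1+p\log s)\,\mu_p(k)=O\big(p^k\log\log m/\sqrt{\log m}\big).$$
Summing over the factors proves this case.

*Case 2: $m_p<\sqrt m$.* Let $\Pi$ be the set of primes $q\ne p$ with $q\mid m$ and $q>s^{3/4}$. Since $m/m_p$ is a product of prime powers of size at most $s$,
$$|\Pi|\ge\frac{\log m}{2\log s}-s^{3/4}=s^{1-o(1)}.$$
Let $\Lambda=\mathbb F_pT/L$, and write
$$\Lambda/\operatorname{rad}\Lambda\cong\prod_i\operatorname{Mat}_{d_i}(\mathbb F_{p^{f_i}}),\qquad\text{so that }\sum_id_i^2f_i\le s.$$

For $q\in\Pi$, let $\Lambda_q$ be the subalgebra of $\Lambda$ spanned by the image of a Sylow $q$-subgroup $D_q$ of $T$. It is semisimple, so it embeds in $\Lambda/\operatorname{rad}\Lambda$. Since $d_i\le\sqrt s<q$, the image of $D_q$ in the $i$th factor is diagonalizable over $\bar{\mathbb F}_p$. Its $\mathbb F_p$-span therefore has dimension at most $d_if_i$. Hence
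$$\dim\Lambda_q\le1+\sum_{i\,:\;q\text{ divides }|\mathrm{GL}_{d_i}(p^{f_i})|}d_if_i.$$

If $q$ divides $|\mathrm{GL}_{d_i}(p^{f_i})|$, then the order $r$ of $p$ modulo $q$ divides $jf_i$ for some $j\le d_i$. As $jf_i\le s$, the divisor bound leaves at most $d_is^{o(1)}$ possibilities for $r$. For each $r$, the conditions $q\le s$, $q\equiv1\pmod r$ and $q\mid p^r-1$ leave at most
$$\min(s/r,\;r\log p)\le\sqrt{s\log p}$$
primes $q$. Consequently
$$\sum_{q\in\Pi}\dim\Lambda_q\le|\Pi|+s^{1/2+o(1)}\sum_id_i^2f_i\le s^{3/2+o(1)}.$$
So some $q\in\Pi$ has $\dim\Lambda_q\le s^{1/2+o(1)}$. By (6.1),
$$\dim U\le\frac{\dim W}{m_q}\dim\Lambda_q\le s^{-1/4+o(1)}\dim W.\qquad∎$$

The next lemma is in the spirit of the fingerprint method of Kleitman and Winston [KW].

**Lemma 6.2.** *Suppose that $d(T)\le h$, and let $h,s\ge1$.*

1. *The algebra $\mathbb F_pT$ has at most $p^{3hs^2}$ right ideals of codimension at most $s$.*
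2. *Every finite $\mathbb F_pT$-module $U$ has a submodule $U_0$, generated by at most $\dim U/s+3hs^2$ elements, such that the annihilator of $U/U_0$ has codimension at most $s$.*

*Proof.* (1) A right ideal of codimension $j$ is determined by the action of the generators of $T$ on the quotient, together with the image of $1$. So the number is at most $\sum_{j\le s}p^{hj^2+j}\le p^{3hs^2}$.

(2) Starting from $0$, adjoin one generator at a time for as long as the dimension of the submodule can be increased by more than $s$. This gives a submodule $U_1$ with at most $\dim U/s$ generators, such that every cyclic submodule of $U/U_1$ has dimension at most $s$.

The annihilator of each vector of $U/U_1$ is thus a right ideal of codimension at most $s$. By (1), one such right ideal $I$ annihilates at least a proportion $p^{-3hs^2}$ of the vectors. The vectors annihilated by $I$ form a subspace, which therefore has codimension at most $3hs^2$. Let $U_0$ be generated by $U_1$ and lifts of a basis of a complementary subspace. Then $UI\subseteq U_0$. ∎

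Now let $P=\prod_{\sigma\in\Sigma}P_\sigma$ be a finite $p$-group on which $T$ acts by automorphisms, with $P_\sigma^t=P_{\sigma t}$. A subgroup is *$T$-generated* by a set if it is generated by the $T$-images of that set.

Let $P=P_1>P_2>\dots>P_{r+1}=1$ be the series defined by $P_{j+1}=[P_j,P]P_j^p$. Each factor $W_j=P_j/P_{j+1}$ is an induced module and is central in $P/P_{j+1}$. For a $T$-invariant subgroup $X\le P$, put
$$X_j=(X\cap P_j)P_{j+1}/P_{j+1}\le W_j.$$
Lifting module generators of every $X_j$ and using (6.1), we obtain the following.

> **(6.2)** For any prime $q\ne p$, every $T$-invariant subgroup of $P$ is $T$-generated by at most $\log_p|P|/m_q$ elements.

**Proposition 6.3.** *Fix a prime $p$ and a constant $C$. Suppose that $n=bm$, $b\le(\log n)^{14}$, $|P_\sigma|\le p^b$ and $d(T)\le\log n$. Then the number of subgroups of $P$ that are $T$-generated by at most $Cn/\log n$ elements is $2^{o(w^2)}$.*

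*Proof.* Put $d=\lfloor Cn/\log n\rfloor$. Fix $\lambda\ge1$ and put $s=\lambda\log m$. We bound the number of subgroups by $p^{(2/\lambda+o(1))w^2}$. This suffices, as $\lambda$ is arbitrary. Note that $|P|\le p^n$ and $r\le b$.

If $m_q>s$ for some prime $q\ne p$, then (6.2) gives the bound $p^{n^2/s}$. So assume otherwise, and let $\phi=o(1)$ be as in Lemma 6.1.

*Fingerprints.* Let $X$ be one of the subgroups to be counted. Apply Lemma 6.2(2) to the Frattini quotient $X/\Phi(X)$ and to each of $X_1,\dots,X_r$. Lift the resulting generators to $X$, using $X\cap P_j$ in the case of $X_j$. Let $B$ be the subgroup that they $T$-generate. The number of generators used is at most $2n/s+3(b+1)s^2\log n$. There are ideals $L_0,\dots,L_r$ of codimension at most $s$ such that
$$L_0\text{ annihilates }X/B\Phi(X),\qquad X_jL_j\subseteq B_j\quad(1\le j\le r).\tag{6.3}$$
By Lemma 6.2(1), there are at most $p^{(2+o(1))n^2/s}$ possibilities for $(B,L_0,\dots,L_r)$. Fix one of them.

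Call a tuple $(x_1,\dots,x_d)\in P^d$ *admissible* if the group $X$ that is $T$-generated by $B,x_1,\dots,x_d$ satisfies (6.3). Its *$j$th approximation* is the tuple of cosets $(BP_jx_i)_{i\le d}$. There is only one first approximation, and the $(r+1)$st approximation determines $X$.

*Claim.* Among admissible tuples with a given $j$th approximation, at most $p^{2\phi d\dim W_j}$ different $(j+1)$st approximations occur.

Define submodules $B_j\le V\le V'\le W_j$ by
$$V=\{v\in W_j:vL_j\subseteq B_j\},\qquad V'=\{v\in W_j:vL_0\subseteq V\}.$$
Lemma 6.1 applies to $V/B_j$ and to $V'/V$. So $\dim V'/B_j\le2\phi\dim W_j$.

Let $(x_i)$ and $(x_i')$ be admissible tuples with the same $j$th approximation, and let $X$ and $X'$ be the corresponding groups. Then $XP_j=X'P_j$. So for each $x\in X$ there is $v\in P_j$ with $xv\in X'$. Let $\theta(x)$ be the image of $v$ in $W_j/V$.

The map $\theta$ is well defined, because $X'_j\le V$ by (6.3). It is a homomorphism, because $W_j$ is central in $P/P_{j+1}$. It commutes with $T$, and it vanishes on $B$ and on $\Phi(X)$. By (6.3), its image is annihilated by $L_0$, and so lies in $V'/V$.

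Now write $x_i'=y_ix_iv_i$ with $y_i\in B$ and $v_i\in P_j$. Then $x_iv_i\in X'$, so the image of $v_i$ in $W_j$ lies in $V'$. By centrality, the coset $BP_{j+1}x_i'$ depends only on $x_i$ and on the image of $v_i$ in $V'/B_j$. Keeping $(x_i)$ fixed and letting $(x_i')$ vary proves the claim.

Multiplying over $j$, each fingerprint gives at most $p^{2\phi dn}=p^{o(w^2)}$ subgroups $X$. ∎

## 7. Counting transitive groups

**Theorem 7.1.** *Fix $0<\delta\le1/4$. There is a family $\mathcal N$ of $2^{o(w^2)}$ subgroups of $S_n$, each with at most $2n^\delta$ orbits, such that every transitive subgroup of $S_n$ has a normal subgroup belonging to $\mathcal N$.*

*Proof.* Let $G$ be transitive, and take $\Sigma,m,b,K,G_0$ as in Lemma 2.1 and (2.1). For each prime $p\le b$, choose a Sylow $p$-subgroup $K_p$ of $K$. By the Frattini argument and (F3), there is a subgroup $T_p\le N_G(K_p)$ that is transitive on $\Sigma$ and has $d(T_p)\le\log n$.

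Let $P^{(p)}\le S_n$ be the direct product of the groups induced by $K_p$ on the individual blocks. It contains $K_p$, is normalized by $T_p$, and has order at most $p^{n/(p-1)}$.

Call the data $\big(\Sigma,G_0,(T_p,P^{(p)})_{p\le b}\big)$ the *frame* of $G$. By (2.1), there are $2^{O(n^2/(\log n)^2)}$ possibilities for $G_0$. Each factor of $P^{(p)}$ is generated by at most $b$ permutations of a block. So the rest of the frame can be specified with $n(\log n)^{O(1)}$ bits. Hence there are $2^{o(w^2)}$ frames.

*Construction of $N$.* Call a prime $p\le b$ *exceptional* if $m_p>\sqrt m$. There is at most one exceptional prime. For every other prime $p\le b$, put $X_p=K_p$. By (F2) and (6.2), this group is $T_p$-generated by at most $4n/((p-1)\log m)$ elements.

Let $H_0$ be generated by $G_0$, all the $T_p$, and these $X_p$. If there is no exceptional prime, then $H_0=G$, and we put $H=N=G$.

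Suppose that $p$ is exceptional. Then $K\cap H_0$ has $p$-power index in $K$, so $G=H_0K_p$. In particular $\log|G:H_0|\le n\log p/(p-1)$. Apply Lemma 5.1 with $c=n^\delta$ to obtain $H$ and $N$. Since $G=H_0K_p$, the additional generators of $H$ can be chosen in $K_p$. Let $X_p$ be the subgroup that they $T_p$-generate.

In both cases $N\trianglelefteq G$, $|H:N|\le2n^\delta$, and
$$H=\langle G_0,\;T_p,\;X_p:p\le b\rangle.$$
Since $H$ is transitive, $N$ has at most $2n^\delta$ orbits. Moreover, there is a constant $C=C(\delta)$ such that every $X_p\le P^{(p)}$ is $T_p$-generated by at most
$$\frac{C\log p}p\cdot\frac n{\log n}$$
elements. Let $\mathcal N$ be the family of all groups $N$ obtained in this way.

*The size of $\mathcal N$.* Fix a frame. Listing generators shows that the logarithm of the number of choices for $X_p$ is at most $2C(\log p)^2w^2/p^2$. The series $\sum_p(\log p)^2/p^2$ converges. So, given $\eta>0$, the primes above some constant $p_0(\eta,\delta)$ contribute at most $\eta w^2$ in total. Each of the finitely many remaining primes contributes $o(w^2)$, by Proposition 6.3. Hence there are $2^{o(w^2)}$ possibilities for $H$.

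Finally, $N$ is the kernel of a homomorphism from $H$ to the symmetric group of degree $\lfloor2n^\delta\rfloor$. Since $d(H)\le\log n!$, there are at most $2^{n^{1+\delta+o(1)}}=2^{o(w^2)}$ such homomorphisms. ∎

**Proof of the upper bound in Theorem 1.2(3).** Fix $\delta$ and let $\mathcal N$ be as in Theorem 7.1. Suppose that $N\in\mathcal N$ is normal in some transitive group. Then $\tilde G=N_{S_n}(N)$ is transitive. Every transitive group containing $N$ as a normal subgroup is determined by its image in $\tilde G/N$.

Put $p=p(n)$ and write $|\tilde G:N|=p^ev$ with $p\nmid v$. By Theorem 4.1 and Lemma 2.2, the logarithm of the number of subgroups of $\tilde G/N$ is at most
$$\tfrac14e^2\log p+\tfrac14(\log v)^2+o(w^2)\le\Big(\frac{\kappa_p^2\log p}{4(1-\delta)}+o(1)\Big)w^2.$$
It is $o(w^2)$ if $n_p\le n^{1-2\delta}$. Since $\log|\mathcal N|=o(w^2)$, the same bounds hold for $\log t(n)$. Letting $\delta\to0$ completes the proof of Theorem 1.2, and hence of Theorem 1.1. ∎
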